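\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{OQ}{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\diver}{div}

\title[Anomalous dissipation in Onsager's H\"older class]
{Anomalous dissipation for the forced Navier--Stokes equations\\ in Onsager's H\"older class}
\author{Claude}
\date{Autonomous unpublished manuscript}

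\begin{document}

\begin{abstract}
We construct smooth solutions of the forced $3d$ Navier--Stokes equations which dissipate a fixed fraction of their energy at every viscosity and are uniformly bounded in $L^\infty_tC^\alpha_x$ for all $\alpha<1/3$. The forces converge in $H^{-1/2}_tL^2_x$, which excludes anomalous dissipation for the Stokes system, and their power converges uniformly. A time-periodic version has Kolmogorov's exponents $\zeta_p=p/3$ for all $p$, throughout the inertial range. With uniformly convergent forces we reach every $\alpha<1/4$, and we prove that this exponent is optimal for $2+\frac12$-dimensional flows with bounded pressure gradient. The main ingredient is an elementary proof that the Obukhov--Corrsin threshold is sharp, uniformly in time, for every H\"older exponent of the velocity.
\end{abstract}

\maketitle

\section{Introduction}

On $\T^3=\R^3/\Z^3$ consider an incompressible fluid with viscosity $\nu\in(0,1]$, driven by a divergence-free force $F_\nu$:
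\begin{equation}\tag{NS}\label{NS}
\partial_tv_\nu+v_\nu\cdot\nabla v_\nu+\nabla p_\nu=\nu\Delta v_\nu+F_\nu,\qquad \diver v_\nu=0 .
\end{equation}
The corresponding inviscid system is
\begin{equation}\tag{E}\label{E}
\partial_tv_0+\diver(v_0\otimes v_0)+\nabla p_0=F_0,\qquad \diver v_0=0 .
\end{equation}
A family of smooth solutions of \eqref{NS} has \emph{anomalous dissipation} if
\begin{equation}\label{AD}
\limsup_{\nu\downarrow0}\ \nu\int_0^1\!\!\int_{\T^3}|\nabla v_\nu|^2\,dx\,dt>0 .
\end{equation}

In the picture of Kolmogorov \cite{K41} and Onsager \cite{Ons}, property \eqref{AD} is the result of a cascade which runs continuously in time, and in which velocity increments over a distance $r$ have size $r^{1/3}$. The function space of this picture is $L^\infty_tC^{1/3}_x$. Above the exponent $1/3$ there is no cascade \cite{CET,DE19}. Below it the Euler equations have non-conservative solutions \cite{Isett}, but their construction does not involve viscosity.

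Bru\`e and De Lellis \cite{BDL} proposed to look for \eqref{AD} with forces that cannot produce it in the linear Stokes system, and they found bounded examples. Bru\`e, Colombo, Crippa, De Lellis and Sorella \cite{BCCDS}, building on \cite{CCS}, obtained for each $\alpha<1/3$ examples bounded in $L^3_tC^\alpha_x$, with forces bounded in $L^{1+\sigma}_tC^\sigma_x$. In those examples the whole loss of energy takes place at one instant, so no H\"older norm stays bounded in time; see \cite{DRI} for the general obstruction. Cheskidov \cite{Ch} and, in four dimensions, Johansson and Sorella \cite{JS} obtained dissipation spread over time. Cheskidov and Peng \cite{CP} refined the time-integrated regularity of the limit.

Our first theorem reaches the class of Kolmogorov and Onsager itself, with one family for all exponents below $1/3$ and with no restriction to a subsequence of viscosities. The forces on $[0,1]\times\T^3$ are extended by zero in time and measured in
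\[
Y=H^{-1/2}\big(\R;L^2(\T^3)\big).
\]
Precompactness in $Y$ excludes \eqref{AD} for the Stokes system (Lemma \ref{l:stokes}), so it meets the criterion of \cite{BDL,BCCDS}. The space $Y$ has the same scaling as $L^1_tL^2_x$, and $L^{1+\sigma}_tC^\sigma_x$ embeds compactly in it.

\begin{maintheorem}[Anomalous dissipation in $L^\infty_tC^{1/3-}_x$]\label{tA}
There are smooth forces $\{F_\nu\}_{\nu\in(0,1]}$, converging in $Y$ to some $F_0$ as $\nu\to0$, with the following property. Let $v_\ini=(0,0,\vt_\ini(x_1,x_2))$, where $\vt_\ini$ is any smooth function of zero mean. Then \eqref{NS} has a smooth solution $v_\nu$ on $[0,1]$ with $v_\nu(0)=v_\ini$, and:
\begin{itemize}
\item[(i)] $\sup_\nu\|v_\nu\|_{L^\infty([0,1];C^\alpha(\T^3))}<\infty$ for every $\alpha<1/3$;
\item[(ii)] $2\nu\int_0^1\|\nabla v_\nu\|_{L^2}^2\,dt\ge\frac{15}{16}\|v_\ini\|_{L^2}^2$ for every $\nu\in(0,1]$;
\item[(iii)] the power $F_\nu\cdot v_\nu$ converges uniformly on $[0,1]\times\T^3$, and its integral tends to $0$.
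\end{itemize}
Moreover $\{v_\nu\}$ is precompact in $C([0,1];C^\alpha(\T^3))$ for $\alpha<1/3$. Every limit point $v_0$ as $\nu\to0$ solves \eqref{E} and satisfies $\|v_0(1)\|_{L^2}\le\frac14\|v_\ini\|_{L^2}$.
\end{maintheorem}

\begin{remark}
These forces are more regular in time than white noise: their primitives converge in $C^{1/2}_tC^0_x$. A bound in $Y$ is not Galilean invariant, and by itself it would not prevent a force from feeding the small scales in resonance with a mean flow. That does not happen here. The forces do no net work in the limit, by (iii), and they do not act on the component which dissipates. Remark \ref{r:signs} shows that they also pass the linear test in the presence of a drift, once their signs are randomized.
\end{remark}

Kolmogorov's theory concerns a stationary regime in which energy enters at large scales. Its main objects are the structure functions
\[
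\mathcal S^\nu_p(r)=\frac1{(2r)^3}\int_{[-r,r]^3}\int_0^1\!\!\int_{\T^3}|v_\nu(t,x+h)-v_\nu(t,x)|^p\,dx\,dt\,dh .
\]

\begin{maintheorem}[Kolmogorov scaling]\label{tB}
Extend the forces of Theorem \ref{tA} to be $1$-periodic in time. There are a smooth $1$-periodic force $G$, independent of $\nu$, and smooth $1$-periodic solutions $v_\nu$ of \eqref{NS} with force $F_\nu+G$, such that:
\begin{itemize}
\item[(i)] $\sup_\nu\|v_\nu\|_{L^\infty(\R;C^\alpha(\T^3))}<\infty$ for every $\alpha<1/3$;
\item[(ii)] the mean dissipation $\nu\int_0^1\|\nabla v_\nu\|^2_{L^2}dt$ lies between two positive constants for all small $\nu$, while the work of $F_\nu$ over a period tends to $0$;
\item[(iii)] for all $p>0$ and $\eps\in(0,3/4)$ there are $C,r_0>0$, independent of $\nu$, such that
\[
C^{-1}r^{p/3+\eps}\le\mathcal S_p^\nu(r)\le Cr^{p/3-\eps}\qquad\text{whenever }\nu^{3/4-\eps}\le r\le r_0 .
\]
\end{itemize}
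\end{maintheorem}

\subsection{H\"older continuous forces and a sharp exponent}

If the forces are required to be bounded, the same construction still gives H\"older bounds which are uniform in time. Below, $C^0$ carries the supremum norm.

\begin{maintheorem}[H\"older continuous forces]\label{tC}
Let $\sigma\in[0,1)$. Theorem \ref{tA} holds with forces converging in $C([0,1];C^\sigma(\T^3))$, provided $1/3$ is replaced by $(1-\sigma)/4$.
\end{maintheorem}

All our solutions are \emph{$2+\frac12$-dimensional}, meaning that $v_\nu,p_\nu,F_\nu$ do not depend on $x_3$, and they have $p_\nu=0$. The same is true of those in \cite{BCCDS}. In this class the exponent of Theorem \ref{tC} is optimal, and the forces in Theorem \ref{tA} have to be rough.

\begin{maintheorem}[Obstructions]\label{tD}
Let $(v_\nu,p_\nu,F_\nu)$ be smooth $2+\frac12$-dimensional solutions of \eqref{NS}, with $v_\nu$ bounded in $L^\infty([0,1];C^\alpha)$ for some $\alpha\in(0,1)$. The initial data may depend on $\nu$. Then \eqref{AD} fails in each of the following cases:
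\begin{itemize}
\item[(i)] $F_\nu-\nabla p_\nu$ is bounded in $L^\infty([0,1];C^\sigma)$ for some $\sigma\in[0,1)$, and $\alpha>(1-\sigma)/4$;
\item[(ii)] $F_\nu$ is bounded in $L^2([0,1]\times\T^3)$, and $\alpha>1-1/\sqrt2\approx0.293$;
\item[(iii)] $F_\nu=0$, and $\alpha>2-\sqrt3\approx0.268$.
\end{itemize}
\end{maintheorem}

Our results have two limitations. The forces depend on $\nu$, as in \cite{BDL,BCCDS}. Also, those of Theorem \ref{tA} do not satisfy the $L^{1+\sigma}_tC^\sigma_x$ bound of \cite{BCCDS}. In particular we do not answer the following question. By Theorem \ref{tD}, a positive answer needs flows which depend on all three coordinates.

\begin{OQ}
Can \eqref{AD} hold together with a uniform bound in $L^\infty_tC^{\alpha}_x$, for $\alpha$ arbitrarily close to $1/3$, when the forces are uniformly bounded or vanish?
\end{OQ}

\subsection{The Obukhov--Corrsin threshold}

The third component of a $2+\frac12$-dimensional flow is a passive scalar. When it is not forced, it solves
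\begin{equation}\label{adv}
\partial_t\vt+u\cdot\nabla\vt=\nu\Delta\vt\qquad\text{on }\T^2 .
\end{equation}
If $u\in L^\infty_tC^a_x$ and the solutions are bounded in $L^\infty_tC^\beta_x$ with $a+2\beta>1$, then there is no anomalous dissipation; see \cite{DEIJ}, where the sharpness of this condition is raised. Theorems \ref{tA}--\ref{tC} come from the construction behind the next result.

\begin{maintheorem}[Sharp anomalous regularization]\label{tE}
For every $a\in(0,1)$ there is a divergence-free $u\in C(\R;C^a(\T^2))$, $1$-periodic in time, such that the following holds. For all $\nu>0$, all $0<\beta<(1-a)/2$ and all bounded data $\vt_\ini$ of zero mean, the solution of \eqref{adv} satisfies
\[
\|\vt(1)\|_{L^2}\le\tfrac14\|\vt_\ini\|_{L^2},\qquad
\|\vt(t)\|_{C^\beta}\le C\,2^{-t}\|\vt_\ini\|_{L^\infty}\ \ (t\ge1),\qquad
\sup_{t\ge0}\|\vt(t)\|_{C^\beta}\le C\|\vt_\ini\|_{C^{(1-a)/2}},
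\]
with $C$ depending only on $a$ and $\beta$.
\end{maintheorem}

Sharpness in time-integrated norms was proved in \cite{CCS}; see also \cite{EL}. Armstrong and Vicol \cite{AV} obtained anomalous dissipation for general data by iterated homogenization, for $a<1/3$ and along a sequence of diffusivities. The result closest to Theorem \ref{tE} is that of Burczak, Sz\'ekelyhidi and Wu \cite{BSW}, who proved in that setting uniform bounds in $L^\infty_tC^\beta_x$ for $a+2\beta<1$. Hess-Childs and Rowan \cite{HR1,HR2} treat all $a<1$, all data and all small diffusivities, and prove regularization in time-integrated Sobolev norms. Our applications need the sharp uniform H\"older bound together with $a\ge1/3$ (Theorem \ref{tA}) or $a\ge1/2$ (Theorem \ref{tC}). To our knowledge this combination is new.

\section{Strategy of the proof}

As in \cite{BDL,BCCDS}, we take $v_\nu=(u_\nu,\vt_\nu)$, where $u_\nu$ is a planar shear flow at each time and $\vt_\nu$ solves \eqref{adv}. The force is $(\partial_tu_\nu-\nu\Delta u_\nu,0)$.

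The planar field consists of short pulses. A pulse of generation $q$ is a shear of wavelength $\ell_q$ which displaces the fluid by $d_q\gg\ell_q$. Between two such pulses there are many pulses of generation $q+1$, and so on. The finer pulses act as a random walk which erases the position of a particle modulo $\ell_q$. Consequently the pulses of generation $q$ also act as a random walk, with steps of size $d_q$. The idea that each scale supplies the diffusivity for the next larger one is that of \cite{AV}. Letting different scales act at different times goes back to the alternating shears of \cite{DEIJ,CCS}, and is also used in \cite{HR1}.

What makes the analysis short is a symmetry. While no generation coarser than $q$ is active, the equation commutes with translations by $\ell_q\Z^2$. The maximum principle then controls the increments of $\vt$ along this lattice without any loss. The classical zero--two law for Markov operators turns a one-step mixing estimate into the correct diffusive rate. No correctors or asymptotic expansions are needed.

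If generation $q$ has time scale about $\ell_q^\gamma$, the velocity has H\"older exponent $1-\gamma$, and the scalar has every exponent below $\gamma/2$. We take $\gamma=2/3$ for Theorems \ref{tA} and \ref{tB}, and $\gamma=(1-\sigma)/2$ for Theorem \ref{tC}.

Theorem \ref{tD} is independent of the construction. It uses the enstrophy balance of the planar flow and, for (i), the fact that particles with bounded acceleration separate slowly.

\section{Construction and properties of the planar velocity field}\label{s:constr}

\subsection{Choice of the parameters}

Fix $\gamma\in(0,1)$ and a large integer $\Lambda_0$, depending only on $\gamma$. For $q\ge0$ put
\[
\Lambda_q=\Lambda_0+q,\qquad \ell_q=(\Lambda_1\cdots\Lambda_q)^{-1}\quad(\ell_0=1),\qquad
\rho_q=\Lambda_q^{-\gamma/2}\log\Lambda_q,\qquad M_q=\rho_q\Lambda_q,
\]
\[
d_q=M_q\ell_q,\qquad \tau_q=2^{q-1}\ell_q^\gamma,\qquad s_q=\Lambda_q^{-6}\tau_q,\qquad n_q=\lfloor\Lambda_q^\gamma/20\rfloor .
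\]
Thus $d_{q+1}=\rho_{q+1}\ell_q$. We use without comment finitely many inequalities which hold for all $q$ once $\Lambda_0$ is large, such as
\begin{equation}\label{large}
1\le M_q\le M_{q+1}\le2M_q,\qquad \rho_q\le\tfrac1{100},\qquad n_q\rho_q^2\ge\tfrac1{21}\log^2\Lambda_q .
\end{equation}
Since $\ell_q\le1/q!$ and $\log\Lambda_q=o(\Lambda_q^\eps)$, for all $K,\eps>0$ we have
\begin{equation}\label{slow}
\Lambda_{q+1}\le C_\eps\ell_q^{-\eps},\qquad \prod_{j=1}^q(K\rho_j)\le C_{K,\eps}\,\ell_q^{\gamma/2-\eps}.
\end{equation}

The sequence $d_q^2/\tau_q$ decreases to $0$. Given $\nu>0$, let $Q=Q(\nu)$ be the number of indices $q\ge1$ with $d_q^2/\tau_q\ge\nu$. Then $Q(\nu)\to\infty$ as $\nu\to0$, and
\begin{equation}\label{Q}
\nu\tau_q\le d_q^2\quad\text{for }1\le q\le Q,\qquad\qquad
\nu\tau_q\ge\tfrac12\ell_q^2\log^2\Lambda_{q+1}\quad\text{for }q\ge Q .
\end{equation}
The second inequality follows from $\nu>d_{q+1}^2/\tau_{q+1}$.

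\subsection{Construction of the velocity field}

We define \emph{$q$-intervals}, of length $\tau_q$, by induction. The only $0$-interval in $[0,1]$ is $[1/2,1]$. Given a $q$-interval, we place in it consecutively, starting from its left endpoint:
\begin{itemize}
\item one $(q+1)$-interval;
\item $4n_{q+1}$ \emph{steps} of generation $q+1$. Each step is an interval of length $s_{q+1}$, called a \emph{pulse} of generation $q+1$, followed by a $(q+1)$-interval.
\end{itemize}
Their total length is at most $5n_{q+1}\tau_{q+1}\le\tau_q/2$. So the second half of a $q$-interval contains no pulse of any generation. We group the steps into $n_{q+1}$ \emph{cycles} of four consecutive steps. The whole pattern is repeated with period $1$. Note that different pulses are disjoint, and that each pulse of generation $q$ is immediately preceded by a $q$-interval.

Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. On the four pulses $[t_0,t_0+s_q]$ of a cycle of generation $q$, the field $u_q$ equals $\frac{d_q}{s_q}\chi\big(\frac{t-t_0}{s_q}\big)$ multiplied, in this order, by
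\[
\sin\Big(\frac{2\pi x_2}{\ell_q}\Big)e_1,\qquad -\sin\Big(\frac{2\pi x_2}{\ell_q}\Big)e_1,\qquad
\sin\Big(\frac{2\pi x_1}{\ell_q}\Big)e_2,\qquad -\sin\Big(\frac{2\pi x_1}{\ell_q}\Big)e_2 .
\]
Outside the pulses of generation $q$ we set $u_q=0$. Each cycle may also be multiplied by an arbitrary sign; nothing below depends on these signs. Let
\[
u^N=\sum_{q=1}^Nu_q,\qquad u=\sum_{q=1}^\infty u_q .
\]
The field $u^N$ is smooth and is a shear flow at each time. Since
\begin{equation}\label{amp}
d_q/s_q\le2\Lambda_q^7\,2^{-q}\,\ell_q^{1-\gamma},
\end{equation}
we have $u^N\to u$ in $C(\R;C^{1-\gamma}(\T^2))$. We also have
\begin{equation}\label{length}
\int_I\|u^N(t)\|_{L^\infty}\,dt\le d_q\qquad\text{for every $q$-interval }I .
\end{equation}
This is trivial for $q\ge N$. It follows for smaller $q$ by downward induction, because $(8n_{q+1}+1)d_{q+1}\le\frac12\Lambda_{q+1}d_{q+1}\le d_q$.

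\begin{prop}\label{p:main}
Let $\nu>0$ and $N\ge Q(\nu)$. Let $P_{s,t}$ be the solution operator of \eqref{adv} with velocity $u^N$, from time $s$ to time $t$. Let $s\in[0,1/2]$, let $0<\beta<\gamma/2$, and let $g$ be smooth with zero mean. Then:
\begin{enumerate}
\item (Dissipation) $\|P_{s,1}g\|_{L^2}\le\frac14\|g\|_{L^2}$.
\item (Propagation of regularity) $\|P_{s,t}g\|_{C^\beta}\le C\|g\|_{C^{\gamma/2}}$ for $t\ge s$.
\item (Regularization) $\|P_{s,t}g\|_{C^\beta}\le C\,2^{-t}\|g\|_{L^\infty}$ for $t\ge1$.
\end{enumerate}
The constant $C$ depends only on $\gamma$ and $\beta$.
\end{prop}

\section{Proof of Proposition \ref{p:main}}

\subsection{Notation and elementary facts}

In this section $\|\cdot\|$ is the supremum norm, or the corresponding operator norm, and $|h|=\max(|h_1|,|h_2|)$. We write $\delta_hg=g(\cdot+h)-g$ and
\[
\omega(g,r)=\sup_{|h|\le r}\|\delta_hg\|,\qquad \omega_q(g)=\omega(g,\ell_q),\qquad [g]_q=\max_{i=1,2}\|\delta_{\ell_qe_i}g\| .
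\]
Then $[g]_q\le\omega_q(g)$ and $\omega(g,kr)\le\lceil k\rceil\,\omega(g,r)$. The average $A_qg(x)=\ell_q^{-2}\int_{[0,\ell_q]^2}g(x+y)\,dy$ satisfies
\begin{equation}\label{avg}
\|g-A_qg\|\le\omega_q(g),\qquad \ell_q\|\partial_iA_qg\|\le[g]_q .
\end{equation}

We call $P_{s,t}$ the operator of the interval $[s,t]$. It has a nonnegative continuous kernel, preserves constants and means, and contracts $L^1$ and $L^\infty$. It is given by
\begin{equation}\label{FK}
P_{s,t}g(x)=\E\,g(X_{t-s}),\qquad X_r=x-\int_0^ru^N(t-r',X_{r'})\,dr'+\sqrt{2\nu}\,B_r ,
\end{equation}
where $B$ is a planar Brownian motion. We shall use three properties.
\begin{itemize}
\item[(P1)] If $(s,t)$ meets no pulse of generation less than $q$, then $P_{s,t}$ commutes with translations by $\ell_q\Z^2$. Hence it does not increase $\|\delta_ag\|$ for $a\in\ell_q\Z^2$.
\item[(P2)] $\omega(P_{s,t}g,r)\le\omega\big(g,\,r+2\int_s^t\|u^N\|\big)$.
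\item[(P3)] If $[s,t]$ lies in a pulse of generation $q$, then $\omega(P_{s,t}g,r)\le\omega(g,8M_qr)$.
\end{itemize}
The first is the periodicity of the field. For the other two, use the same Brownian motion in \eqref{FK} for two starting points. In a pulse, their separation across the shear is constant. So their separation along the shear changes by at most $2\pi M_qr$.

\subsection{The random walk}

The next lemma is a quantitative form of the zero--two law \cite{OS}. Its proof is the operator version of Mineka's coupling \cite{Min}. By a Markov operator we mean an integral operator with nonnegative continuous kernel which fixes the constants.

\begin{lemma}\label{l:02}
Let $U_1,\dots,U_m$ be Markov operators on $\T^2$ which commute with the translation $\mathsf Tg=g(\cdot+a)$. If $\|\delta_aU_j\|\le1$ for all $j$, then $\|\delta_aU_m\cdots U_1\|\le3/\sqrt m$.
\end{lemma}

\begin{proof}
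Let $\kappa$ be the kernel of $U_j$ and put $k(x,y)=\min\{\kappa(x,y),\kappa(x-a,y)\}$. The hypothesis gives $\mu(x):=\int k(x,y)\,dy\ge1/2$. Both $k$ and $\mu$ are invariant under the simultaneous shift of their arguments by $a$. So the Markov operator $K_j$ with kernel $k/\mu$ commutes with $\mathsf T$.

The kernel of $\frac14(I+\mathsf T)K_j$ is $\big(k(x,y)+k(x+a,y)\big)/(4\mu(x))$. It is at most $\kappa(x,y)$ and has mass $1/2$. Therefore
\[
U_j=\frac12\,\frac{I+\mathsf T}2\,K_j+\frac12K_j',
\]
where $K'_j$ is also a Markov operator commuting with $\mathsf T$. Since the binomial coefficients are unimodal,
\[
\Big\|(\mathsf T-I)\Big(\frac{I+\mathsf T}2\Big)^i\Big\|\le2^{1-i}\binom i{\lfloor i/2\rfloor}\le\frac2{\sqrt{i+1}} .
\]
Expanding the product and using the Cauchy--Schwarz inequality, we obtain
\[
\|\delta_aU_m\cdots U_1\|\le2^{-m}\sum_{i=0}^m\binom mi\frac2{\sqrt{i+1}}\le2\Big(\frac2{m+1}\Big)^{1/2}.\qedhere
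\]
\end{proof}

The property which passes from fine to coarse scales is the following:
\begin{equation}\tag{$\mathrm H_q$}\label{H}
\omega_q(Dg)\le\tfrac1{32}\|g\|\qquad\text{for all $g$, whenever $D$ is the operator of a $q$-interval.}
\end{equation}

\begin{lemma}\label{l:walk}
Let $1\le q\le Q$ and assume \eqref{H}. If $U$ is the operator of $m$ consecutive cycles of generation $q$, then
\[
\|\delta_aU\|\le C_1\Big(1+\frac{|a|}{d_q}\Big)\frac1{\sqrt m}\qquad\text{for all }a\in\ell_q\Z^2,
\]
with an absolute constant $C_1$.
\end{lemma}

\begin{proof}
Let $\varrho\in L^1(\R)$ be the density of $\sin(2\pi\varphi)$, where $\varphi$ is uniform in $[0,1]$. Choose $c_0>0$ such that $\|\varrho(\cdot+y)-\varrho\|_{L^1}\le1/2$ for $|y|\le c_0$. We may assume $c_0d_q\ge\ell_q$. Every $a\in\ell_q\Z^2$ is then a sum of at most $C(1+|a|/d_q)$ lattice vectors which are parallel to the axes and have length at most $c_0d_q$. By Lemma \ref{l:02}, it suffices to show that $\|\delta_aU\|\le1$ for such a vector and a single cycle.

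Say that $a$ is parallel to $e_1$. The cycle contains a factor $D'SD$, where $S$ is the operator of its second pulse and $D,D'$ are those of the adjacent $q$-intervals. (For $e_2$ use the fourth pulse.) By (P1) it suffices to prove that $\|\delta_aD'SDg\|\le1$ when $\|g\|\le1$. Put $\eta=1/32$ and $f=Dg$, so that $\|f\|\le1$ and $\omega_q(f)\le\eta$.

First we remove the diffusion from the pulse. Let $\Phi(x)=x\pm d_q\sin(2\pi x_2/\ell_q)e_1$ be the value of $X_{s_q}$ in \eqref{FK} when $B=0$. By \eqref{Q},
\[
\E|X_{s_q}-\Phi(x)|\le8M_q\sqrt{2\nu}\;\E\sup_{r\le s_q}|B_r|\le CM_q\sqrt{\nu s_q}\le CM_q^2\Lambda_q^{-3}\ell_q\le\ell_q .
\]
Since $|f(y)-f(z)|\le(1+|y-z|/\ell_q)\eta$, this gives $\|Sf-f\circ\Phi\|\le2\eta$.

Next let $\mathcal A$ be the average over the translations by $j\ell_{q+1}e_2$, $0\le j<\Lambda_{q+1}$, and let
\[
\bar f(x)=\int_0^1f\big(x+d_q\sin(2\pi\varphi)e_1\big)\,d\varphi .
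\]
Compare $\mathcal A(f\circ\Phi)(x)$ with this integral, cut into $\Lambda_{q+1}$ equal arcs. Corresponding arguments of $f$ differ by at most $\max(\ell_q,2\pi d_q/\Lambda_{q+1})=\ell_q$. Hence $\|\mathcal A(f\circ\Phi)-\bar f\|\le\eta$, and so $\|\mathcal ASf-\bar f\|\le3\eta$. The choice of $c_0$ gives $\|\delta_a\bar f\|\le1/2$. Thus $h=\delta_aSf$ satisfies
\[
\|h\|\le2,\qquad\|\mathcal Ah\|\le\tfrac12+6\eta .
\]

Finally, $\mathcal A$ commutes with $D'$ by (P1). Using \eqref{H} once more,
\[
\|\delta_aD'Sf\|=\|D'h\|\le\|D'\mathcal Ah\|+\omega_q(D'h)\le\tfrac12+8\eta\le1 .\qedhere
\]
\end{proof}

\subsection{From one scale to the next}

Estimate \eqref{erase} below says that, at the end of a $q$-interval, the solution behaves down to the scale $d_{q+1}$ like a Lipschitz function. Its slope is dictated by the lattice increments $[g]_q$, and the oscillations inside a cell have been almost forgotten.

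\begin{lemma}\label{l:erase}
Property \eqref{H} holds for every $q\ge0$. Moreover, with an absolute constant $C_0$, the operator $D$ of any $q$-interval $I$ satisfies
\begin{equation}\label{erase}
\omega(Dg,d_{q+1})\le C_0\,\rho_{q+1}[g]_q+\Lambda_{q+1}^{-4}\,\omega_q(g).
\end{equation}
If $q<Q$, then \eqref{erase} also holds when the evolution is stopped at the beginning of the last $(q+1)$-interval in $I$. If $q\ge Q$, then $\ell_q\|\partial_iDg\|\le3\omega_q(g)$.
\end{lemma}

\begin{proof}
We drop the index $q+1$ from $\Lambda,\rho,M,d,n$. Let $k=\lceil10\log\Lambda\rceil$, so that $2^{1-k}\le\Lambda^{-6}$. If $P$ is the operator of an initial segment of $I$, then (P1), (P2) and \eqref{length} give
\begin{equation}\label{crude}
[Pg]_q\le[g]_q,\qquad \omega_q(Pg)\le\omega(g,\ell_q+2d_q)\le\Lambda\,\omega_q(g).
\end{equation}

\smallskip
\noindent\emph{Case $q\ge Q$.} Write $D=e^{\nu\tau_q\Delta/2}P$, where $P$ is the operator of the first half of $I$. Recall that $\|\partial_ie^{t\Delta}\|\le t^{-1/2}$. By \eqref{Q} we get $\omega_q(Dg)\le4\|g\|/\log\Lambda$, which gives \eqref{H}.

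Let $U=e^{16\ell_q^2\Delta}$. Then $\ell_q\|\partial_iU\|\le1/4$, so $\|Uh-A_qUh\|\le\frac12\|h\|$. Together with \eqref{avg}, this gives for any $f$
\[
\ell_q\|\partial_iUf\|\le2\omega_q(f),\qquad \ell_q\|\partial_iUf\|\le[f]_q+\tfrac12\ell_q\|\partial_if\| .
\]
By \eqref{Q}, $e^{\nu\tau_q\Delta/2}$ is the product of $U^{k+1}$ and a further heat operator. Apply the first inequality once and the second one $k$ times. With \eqref{crude} we find
\[
\ell_q\|\partial_iDg\|\le2[g]_q+2^{1-k}\Lambda\,\omega_q(g)\le2[g]_q+\Lambda^{-5}\omega_q(g).
\]
This proves the gradient bound and, since $d=\rho\ell_q$, also \eqref{erase}.

\smallskip
\noindent\emph{Case $q<Q$.} We argue by downward induction, so we may assume $(\mathrm H_{q+1})$. Put
\[
\Gamma(f)=\max\{\|\delta_af\|:\ a\in\ell_{q+1}\Z^2,\ |a|\le d\}.
\]
This quantity does not increase during $I$. It satisfies
\[
\omega(f,d)\le\Gamma(f)+\omega_{q+1}(f),\qquad [f]_{q+1}\le\Gamma(f)\le2M[f]_{q+1}.
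\]

Let $T$ be the operator of one step of generation $q+1$. Split $f=A_{q+1}f+f'$. By $(\mathrm H_{q+1})$ and \eqref{avg}, $\omega_{q+1}(Tf')\le\frac1{32}\omega_{q+1}(f)$. By (P2), \eqref{length} and \eqref{avg},
\[
\omega_{q+1}(TA_{q+1}f)\le\omega(A_{q+1}f,5d)\le5\big(\Gamma(f)+2[f]_{q+1}\big)\le15\,\Gamma(f).
\]
Hence
\begin{equation}\label{step}
\omega_{q+1}(Tf)\le\tfrac1{32}\omega_{q+1}(f)+15\,\Gamma(f).
\end{equation}

Now write $D=RP''P'$. Here $P'$ covers the first $(q+1)$-interval and the first $\lfloor n/2\rfloor$ cycles. The operator $P''$ covers all remaining steps except the last, and there are at least $n$ of these. The operator $R$ covers the rest of $I$; for the stopped evolution it covers only the last pulse. In both cases $\omega(Rf,d)\le5\omega(f,d)$ by (P2). Iterating \eqref{step}, we obtain
\begin{equation}\label{half}
\omega(Dg,d)\le85\,\Gamma(P'g)+2^{-n}\omega_{q+1}(P'g).
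\end{equation}

Lemma \ref{l:walk} gives $\Gamma(P'g)\le Cn^{-1/2}\|g\|$. Therefore, by \eqref{half} and \eqref{large},
\[
\omega_q(Dg)\le\frac2\rho\,\omega(Dg,d)\le\frac{C}{\rho\sqrt n}\|g\|\le\frac{C'}{\log\Lambda}\|g\|,
\]
with absolute constants. For $\Lambda_0$ large this is \eqref{H}, and the induction closes.

It remains to prove \eqref{erase}. Let $m=\lceil16C_1^2\rho^{-2}\rceil$, and let $U$ be the operator of $m$ consecutive cycles. By Lemma \ref{l:walk}, $\|\delta_aU\|\le1/2$ for all $a\in\ell_{q+1}\Z^2$ with $|a|\le\ell_q$. Let $\mathcal A_i$ be the average over the translations by $j\ell_{q+1}e_i$, $0\le j<\Lambda$. It commutes with $U$, so
\[
\|Uh\|\le\|\mathcal A_ih\|+\tfrac12\|h\| .
\]
For $h=\delta_{\ell_{q+1}e_i}f$ the average telescopes to $\mathcal A_ih=\Lambda^{-1}\delta_{\ell_qe_i}f$. Thus
\[
[Uf]_{q+1}\le\Lambda^{-1}[f]_q+\tfrac12[f]_{q+1}.
\]
By \eqref{large} we have $km\le\lfloor n/2\rfloor$, so $P'$ contains $k$ such factors. The other factors increase neither seminorm. Consequently
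\[
\Gamma(P'g)\le2M[P'g]_{q+1}\le4\rho\,[g]_q+2^{1-k}M\,\omega_q(g).
\]
Inserting this and \eqref{crude} in \eqref{half} gives \eqref{erase} with $C_0=340$.
\end{proof}

\subsection{Conclusion} Write $\vt(t)=P_{s,t}g$.

\medskip
\noindent\textbf{Proof of (1).}
Let $\Pi$ be the projection onto constants. Since $\ell_0=1$, property $(\mathrm H_0)$ shows that $P_{s,1}-\Pi$ has norm at most $1/32$ on $L^\infty$. Its norm on $L^1$ is at most $2$. By interpolation its norm on $L^2$ is at most $1/4$.

\medskip
\noindent\textbf{Proof of (2).}
Let $\max(\beta,\gamma/4)<\beta'<\gamma/2$. We prove the stronger bound
\begin{equation}\label{prop}
\|\vt(t)\|_{C^\beta}\le C\|g\|_{C^{\beta'}}\qquad(t\ge s).
\end{equation}
Define $b_0=1$ and $b_q=b_{q-1}\max\{16C_0\rho_q,\Lambda_q^{-\beta'}\}$. Then $b_q\le b_{q-1}/2$. The second term in the maximum is the larger one for large $q$, so $\ell_q^{\beta'}\le b_q\le C\ell_q^{\beta'}$. Fix $t_*>s$ and put
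\[
X=\sup_{q\ge0}\ \sup_{s\le t\le t_*}\ [\vt(t)]_q/b_q .
\]
This is finite because $\vt$ is smooth. The term with $q=0$ vanishes by periodicity. Summing the inequalities $\omega_q\le2\Lambda_{q+1}[\,\cdot\,]_{q+1}+\omega_{q+1}$, we find
\begin{equation}\label{chain}
\omega_q(\vt(t))\le2X\sum_{j>q}\Lambda_jb_j\le8X\Lambda_{q+1}b_{q+1}\qquad(s\le t\le t_*).
\end{equation}

Fix $q\ge0$ and $t\in[s,t_*]$. If no pulse of generation at most $q$ begins in $[s,t)$, then (P1) gives $[\vt(t)]_{q+1}\le\|g\|_{C^{\beta'}}b_{q+1}$.

Otherwise let $t_0$ be the beginning of the last such pulse, and let $j\le q$ be its generation. By (P1), (P3) and $M_j\le M_{q+1}$,
\[
[\vt(t)]_{q+1}\le\omega\big(\vt(t_0),8M_j\ell_{q+1}\big)\le8\,\omega\big(\vt(t_0),d_{q+1}\big).
\]
The time $t_0$ is the right endpoint of a $j$-interval contained in $[s,t_0]$. Let $[t_1,t_2]$ be the last $q$-interval in that $j$-interval. On $[t_2,t_0]$ there are no pulses, so $\omega(\cdot,d_{q+1})$ does not increase there. We apply \eqref{erase} on $[t_1,t_2]$, and then \eqref{chain} at time $t_1$:
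\[
[\vt(t)]_{q+1}\le8C_0\rho_{q+1}Xb_q+64\Lambda_{q+1}^{-3}Xb_{q+1}\le\tfrac34Xb_{q+1}.
\]

The two cases give $X\le\max\{\|g\|_{C^{\beta'}},\frac34X\}$, and so $X\le\|g\|_{C^{\beta'}}$. For $\ell_{q+1}\le r\le\ell_q$, estimates \eqref{chain} and \eqref{slow} now yield $\omega(\vt(t),r)\le Cr^\beta\|g\|_{C^{\beta'}}$. Since $t_*$ is arbitrary, \eqref{prop} follows.

\medskip
\noindent\textbf{Proof of (3).}
We first take $t=1$. Let $t_q$ be the left endpoint of the last $q$-interval in $[0,1]$, and let $y_q=\omega(\vt(t_q),d_q)$. Then $y_0\le2\|g\|$. For $q<Q$, the stopped version of \eqref{erase} gives $y_{q+1}\le(C_0+1)\rho_{q+1}y_q$. By \eqref{slow},
\[
y_q\le C\ell_{q+1}^\beta\|g\|\qquad(q\le Q).
\]
There are no pulses between the last $q$-interval and time $1$. So (P2) and \eqref{length} give $\omega_q(\vt(1))\le3y_q$, and the last statement of Lemma \ref{l:erase} gives $\ell_Q\|\partial_i\vt(1)\|\le3y_Q$. Using the first bound for distances above $\ell_Q$ and the second below $\ell_Q$, we obtain
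\begin{equation}\label{reg}
\|P_{s,1}g\|_{C^\beta}\le C\|g\|\qquad\text{for every }\beta<\gamma/2 .
\end{equation}

Now let $j\le t<j+1$ with $j\ge1$ an integer. Each of the first $j-1$ periods divides the supremum norm by at least $32$, as seen in the proof of (1). We then apply \eqref{reg} with exponent $\beta'$ on the $j$-th period, and \eqref{prop} on $[j,t]$. \qed

\section{Solutions of the forced $3d$ Navier--Stokes equations}

Let $u_\nu=u^{Q(\nu)}$, and let $P_{s,t}$ be the corresponding solution operator. Set
\begin{equation}\label{ansatz}
v_\nu=\begin{pmatrix}u_\nu\\ \vt_\nu\end{pmatrix},\qquad \vt_\nu(t)=P_{0,t}\vt_\ini,\qquad
F_\nu=\begin{pmatrix}\partial_tu_\nu-\nu\Delta u_\nu\\0\end{pmatrix},\qquad
F_0=\begin{pmatrix}\partial_tu\\0\end{pmatrix}.
\end{equation}
We have $u_\nu\cdot\nabla u_\nu=0$ and $u_\nu(0)=u_\nu(1)=0$. So $v_\nu$ is a smooth solution of \eqref{NS} with $p_\nu=0$ and datum $v_\ini$. By weak--strong uniqueness it is the only Leray--Hopf solution.

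\begin{lemma}\label{l:force}
Let $\gamma\le2/3$. As $\nu\to0$:
\begin{itemize}
\item[(a)] $F_\nu\to F_0$ in $Y$, and the primitives $\int_0^tF_\nu$ converge in $C^{1/2}([0,1];C^0)$;
\item[(b)] $F_\nu\cdot v_\nu$ converges uniformly, and $\int_0^1\!\int F_\nu\cdot v_\nu=\nu\int_0^1\|\nabla u_\nu\|^2_{L^2}\to0$;
\item[(c)] if $\gamma=(1-\sigma)/2$ with $\sigma\in[0,1)$, then $F_\nu\to F_0$ in $C([0,1];C^\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The planar part of $F_\nu$ is $\sum_{q\le Q}f_q$, where
\[
f_q=\partial_tV_q,\qquad V_q=u_q+4\pi^2\nu\ell_q^{-2}\int_0^tu_q\,dt' .
\]
The pulses of a cycle cancel in pairs. So the last integral is bounded by $d_q$ and vanishes outside the cycles of generation $q$. For $q\le Q$, \eqref{Q} gives $\nu\ell_q^{-2}\le M_q^2/\tau_q\le1/s_q$. Hence
\[
\|V_q\|_{L^\infty}\le Cd_q/s_q,\qquad \|f_q\|_{L^\infty}\le Cd_q/s_q^2 .
\]
Put $\eps_q=d_qs_q^{-3/2}$. Since $\gamma\le2/3$, we have $\eps_q\le C\Lambda_q^{10}2^{-3q/2}$, which is summable. By interpolation in time, $V_q$ has norm at most $C\eps_q$ in both $C^{1/2}_tC^0_x$ and $H^{1/2}_tL^2_x$. Therefore
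\[
\|f_q\|_Y\le C\eps_q,\qquad |f_q\cdot u_q|+\nu|\nabla u_q|^2\le C\eps_q^2 .
\]
In case (c) we also have
\[
\sup_t\|f_q(t)\|_{C^\sigma}\le C\ell_q^{-\sigma}d_q/s_q^2\le C\Lambda_q^{13}4^{-q}.
\]
For fixed $q$, $V_q\to u_q$ smoothly as $\nu\to0$. Fields $f_q$ and $u_j$ with $q\ne j$ have disjoint supports in time. All the convergence statements now follow by dominated convergence for series. The identity in (b) is the energy balance of $u_\nu$.
\end{proof}

The next lemma justifies the choice of $Y$.

\begin{lemma}\label{l:stokes}
Let $\{F_\nu\}$ be any family of smooth divergence-free forces on $[0,1]\times\T^3$ which is precompact in $Y$. Let $w_\nu$ solve $\partial_tw_\nu=\nu\Delta w_\nu+F_\nu$ with a fixed datum in $L^2$. Then $\nu\int_0^1\|\nabla w_\nu\|_{L^2}^2\,dt\to0$.
\end{lemma}

\begin{proof}
The contribution of the datum tends to $0$ by dominated convergence in Fourier series, so we assume that the datum vanishes. The functions $G_\nu=e^{-t}F_\nu$ are precompact in $Y$. Put $\mu=4\pi^2\nu|k|^2$. By Plancherel's theorem,
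\[
\nu\int_0^\infty e^{-2t}\|\nabla w_\nu\|_{L^2}^2\,dt=\sum_{k\in\Z^3}\int_\R\frac{\mu}{(1+\mu)^2+\xi^2}\,|\widehat G_\nu(\xi,k)|^2\,\frac{d\xi}{2\pi}.
\]
The fraction is at most $\frac12(1+\xi^2)^{-1/2}$ and tends to $0$ pointwise as $\nu\to0$. So these quadratic forms are uniformly bounded on $Y$ and tend to $0$ at each element of $Y$. Hence they tend to $0$ uniformly on compact sets.
\end{proof}

\begin{remark}\label{r:signs}
Give the cycles in $[0,1]$ independent symmetric random signs. Our theorems hold for every realization. Let $b$ be any fixed smooth divergence-free drift, and solve
\[
\partial_tw_\nu+b\cdot\nabla w_\nu+\nabla\pi_\nu=\nu\Delta w_\nu+F_\nu,\qquad \diver w_\nu=0,\qquad w_\nu(0)=0 .
\]
Then $\E\,\nu\int_0^1\|\nabla w_\nu\|_{L^2}^2\,dt\to0$. Indeed, by independence this expectation is the sum of the dissipations caused by the single cycles, and each of them tends to $0$. By the energy inequality a cycle of generation $q$ contributes at most $C(d_q/s_q)^2$. There are at most $1/\tau_q$ such cycles, so the series is dominated by $C\sum_q\eps_q^2$.
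\end{remark}

We also recall the commutator identity of \cite{CET}. Let $\varphi_r$ be an even standard mollifier supported in $[-r,r]^2$, and write $z_r=z*\varphi_r$. Suppose that $z$ is smooth and solves $\partial_tz+w\cdot\nabla z=\nu\Delta z+h$ on $\T^2$, with $\diver w=0$. Subtracting the energy balances of $z$ and $z_r$ gives
\begin{equation}\label{CET}
\frac12\frac d{dt}\big(\|z\|_{L^2}^2-\|z_r\|_{L^2}^2\big)+\nu\|\nabla z\|_{L^2}^2
=\nu\|\nabla z_r\|_{L^2}^2-\int\mathcal R_r\cdot\nabla z_r+\int h\,\big(z-(z_r)_r\big),
\end{equation}
where
\[
\mathcal R_r=\int\varphi_r(y)\,\delta_yw\,\delta_yz\,dy-(w_r-w)(z_r-z),\qquad
\nabla z_r=-\int\nabla\varphi_r(y)\,\delta_yz\,dy .
\]

\section{Proof of Theorems \ref{tA}, \ref{tB}, \ref{tC} and \ref{tE}}

\noindent\textbf{Proof of Theorem \ref{tE}.}
Take $\gamma=1-a$ and the field $u$ of Section \ref{s:constr}. Fix $\nu>0$. Since $u^N\to u$ uniformly, the energy estimate shows that the solutions with velocity $u^N$ converge in $L^2$, locally uniformly in time, to the solution with velocity $u$. The bounds of Proposition \ref{p:main} do not depend on $N\ge Q(\nu)$, so they pass to the limit. Non-smooth data are handled by mollification. \qed

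\medskip
\noindent\textbf{Proof of Theorems \ref{tA} and \ref{tC}.}
Take $\gamma=2/3$ and $\gamma=(1-\sigma)/2$ respectively, and use \eqref{ansatz}. The convergence of the forces and statement (iii) are Lemma \ref{l:force}. Since $1-\gamma\ge\gamma/2$, statement (i) follows from \eqref{amp} and Proposition \ref{p:main}(2). Statement (ii) follows from Proposition \ref{p:main}(1):
\[
2\nu\int_0^1\|\nabla\vt_\nu\|_{L^2}^2\,dt=\|\vt_\ini\|_{L^2}^2-\|\vt_\nu(1)\|_{L^2}^2\ge\tfrac{15}{16}\|\vt_\ini\|_{L^2}^2 .
\]

By (i) and \eqref{FK}, $\|\vt_\nu(t)-\vt_\nu(s)\|_{L^\infty}\le C|t-s|^{\alpha/2}$ uniformly in $\nu\le1$. The Arzel\`a--Ascoli theorem and interpolation give precompactness in $C([0,1];C^\alpha)$ for every $\alpha<\gamma/2$. Uniform convergence lets us pass to the limit in the weak form of \eqref{NS} and in the bound $\|v_\nu(1)\|_{L^2}\le\frac14\|v_\ini\|_{L^2}$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{tB}.}
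Take $\gamma=2/3$. Let $g\in C^\infty(\T^2)$ have zero mean and $\|g\|_{L^2}=1$. Let $\psi$ be the $1$-periodic extension of a nonnegative function in $C_c^\infty(0,1/2)$ with integral $1$. Put
\[
G=(0,0,\psi(t)g),\qquad \vt_\nu(t)=\int_{-\infty}^t\psi(s)\,P_{s,t}g\,ds,\qquad v_\nu=(u_\nu,\vt_\nu).
\]
By Proposition \ref{p:main}(2) and (3), the integral converges in $C^\alpha$ for $\alpha<1/3$, with bounds independent of $t$ and $\nu$. So $v_\nu$ is a $1$-periodic solution with force $F_\nu+G$, smooth by parabolic regularity, and (i) holds.

For (ii), Lemma \ref{l:force}(b) shows that the work of $F_\nu$ and the dissipation of $u_\nu$ tend to $0$. By periodicity, and since $u_\nu=0$ on $[0,1/2]$,
\[
\nu\int_0^1\|\nabla\vt_\nu\|_{L^2}^2\,dt
=\int_0^{1/2}\psi(t)\big\langle g,e^{\nu t\Delta}\vt_\nu(0)\big\rangle\,dt
+\int_0^{1/2}\!\!\int_0^t\psi(t)\psi(s)\big\langle g,e^{\nu(t-s)\Delta}g\big\rangle\,ds\,dt .
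\]
The second term tends to $1/2$. By Proposition \ref{p:main}(1), the first is bounded in absolute value by $\|\vt_\nu(0)\|_{L^2}\le\sum_{j\ge1}4^{-j}=1/3$. So the left-hand side lies in $[1/7,1]$ for small $\nu$.

The upper bound in (iii) follows from (i). For the lower bound, integrate \eqref{CET} with $z=\vt_\nu$ over a period and use H\"older's inequality. For small $\nu$ this gives
\[
\tfrac17\le C_\alpha\,\nu r^{2\alpha-2}+C\,r^{-1}\mathcal S_3^\nu(r)+C_\alpha r^\alpha .
\]
If $r\ge\nu^{3/4-\eps}$ and $\alpha$ is close enough to $1/3$, then $\nu r^{2\alpha-2}$ is bounded by a positive power of $r$. Hence
\[
\mathcal S_3^\nu(r)\ge c\,r\qquad\text{for }\nu^{3/4-\eps}\le r\le r_0,
\]
provided $r_0$ is small; this range is empty unless $\nu$ is small. For $p\ge3$, Jensen's inequality gives $\mathcal S_p^\nu\ge(\mathcal S_3^\nu)^{p/3}$. For $p<3$, statement (i) gives $\mathcal S_3^\nu(r)\le(C_\alpha r^\alpha)^{3-p}\mathcal S_p^\nu(r)$, and we take $\alpha$ close to $1/3$. \qed

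\section{Proof of Theorem \ref{tD}}

We drop the index $\nu$ and regard all fields as functions on $\T^2$. In this section $u$ and $f$ denote the planar parts of $v$ and $F$, and constants do not depend on $\nu$. In all three cases $F$ is bounded in $L^2_{t,x}$; in case (i) this is because $F$ is the Leray projection of $F-\nabla p$.

We first bound the planar enstrophy $Z=\|\nabla u\|_{L^2}^2$. The field $u$ solves the $2d$ Navier--Stokes equations, so
\[
Z'+\nu\|\Delta u\|_{L^2}^2\le\nu^{-1}\|f\|_{L^2}^2 .
\]
Splitting $u=u_r+(u-u_r)$ gives $Z^{1/2}\le C(r^{\alpha-1}+r\|\Delta u\|_{L^2})$ for all $r>0$. Optimizing in $r$,
\[
\|\Delta u\|_{L^2}^2\ge cZ^m,\qquad m=\frac{2-\alpha}{1-\alpha}>2 .
\]
Given $Z_0>0$, multiply the differential inequality by $(Z+Z_0)^{1-m}$ and integrate. The term with $Z'$ is bounded in absolute value by $Z_0^{2-m}/(m-2)$. Treating the sets $\{Z\le Z_0\}$ and $\{Z>Z_0\}$ separately, we obtain
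\[
\int_0^1Z\,dt\le Z_0+C\nu^{-1}Z_0^{2-m}+C\nu^{-2}Z_0^{1-m}\|f\|^2_{L^2_{t,x}} .
\]
Choose $Z_0=\nu^{-2/m}$ in general, and $Z_0=\nu^{-1/(m-1)}$ if $f=0$. Then
\begin{equation}\label{ens}
\int_0^1\|\nabla u\|_{L^2}^2\,dt\le C\nu^{-2\lambda},\qquad
\lambda=\frac{1-\alpha}{2-\alpha}\ \text{ in general},\qquad \lambda=\frac{1-\alpha}2\ \text{ if }f=0 .
\end{equation}
Since $\lambda<1/2$, the planar dissipation $\mathcal D=\nu\int_0^1\|\nabla u\|^2_{L^2}\,dt$ tends to $0$.

\medskip
\noindent\textbf{Proof of (i).}
We use the Lagrangian form of the dissipation, in the spirit of \cite{DE17}. Let $h=F-\nabla p$ and fix $0<\delta\le t\le1$. Let $X$ and $X'$ start from the same point, uniformly distributed in $[0,1]^2$, and solve
\[
dX_s=-u(t-s,X_s)\,ds+\sqrt{2\nu}\,dB_s
\]
in $\R^2$ with independent Brownian motions. By It\^o's formula and \eqref{NS},
\begin{equation}\label{ito}
v(t-s,X_s)-v(t-s,X'_s)=\mathcal M_s-\int_0^s\big(h(t-r,X_r)-h(t-r,X'_r)\big)\,dr,
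\end{equation}
where $\mathcal M$ is a martingale. Each of $X_s$ and $X'_s$ is uniformly distributed modulo $\Z^2$. So the components of $\mathcal M$ satisfy
\begin{equation}\label{iso}
\E|\mathcal M^j_s|^2=4\nu\int_{t-s}^t\|\nabla v^j\|_{L^2}^2\,dt' .
\end{equation}

Let $R=\sup_{s\le\delta}(\E|X_s-X_s'|^2)^{1/2}$, which is finite. Integrating the first two components of \eqref{ito} in $s$ gives
\[
R\le C\sqrt\nu+C\sqrt{\mathcal D}+C\delta^2R^\sigma .
\]
By Young's inequality, $R\le C\delta^{2/(1-\sigma)}+o(1)$ as $\nu\to0$, uniformly in $t$. Now use \eqref{ito} and \eqref{iso} for all three components, together with the H\"older bound on $v$:
\[
\nu\int_{t-\delta}^t\|\nabla v\|_{L^2}^2\,dt'\le CR^{2\alpha}+C\delta^2 .
\]
Take $1/\delta$ to be an integer and sum over $1/\delta$ intervals. This yields
\[
\limsup_{\nu\downarrow0}\ \nu\int_0^1\|\nabla v\|_{L^2}^2\,dt\le C\delta^{\frac{4\alpha}{1-\sigma}-1}+C\delta .
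\]
Since $4\alpha>1-\sigma$, the right-hand side tends to $0$ with $\delta$.

\medskip
\noindent\textbf{Proof of (ii) and (iii).}
Apply \eqref{CET} with $w=u$ to each component of $v$, and add the results. The pressure drops out because $v$ is divergence free. We have $\|\mathcal R_r\|_{L^1}\le Cr^{1+\alpha}\|\nabla u\|_{L^2}$ and $\|\nabla v_r\|_{L^\infty}\le Cr^{\alpha-1}$. With \eqref{ens} this gives
\[
\nu\int_0^1\|\nabla v\|_{L^2}^2\,dt\le C\big(r^\alpha+\nu r^{2\alpha-2}+\nu^{-\lambda}r^{2\alpha}\big).
\]
Take $r=\nu^\theta$. The right-hand side tends to $0$ if
\[
\frac\lambda{2\alpha}<\theta<\frac1{2-2\alpha},
\]
and such a $\theta$ exists when $\lambda<\alpha/(1-\alpha)$. For the two values of $\lambda$ in \eqref{ens}, this condition reads $2\alpha^2-4\alpha+1<0$ and $\alpha^2-4\alpha+1<0$ respectively. For $\alpha\in(0,1)$ these are the conditions $\alpha>1-1/\sqrt2$ and $\alpha>2-\sqrt3$. \qed

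\end{document}
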